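\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\sH{{\mathcal H}}
\newcommand\sR{{\mathcal R}}
\newcommand\sC{{\mathcal C}}
\newcommand\sI{{\mathcal I}}
\newcommand\sE{{\mathcal E}}
\newcommand\eps{\epsilon}
\newcommand\oo{\infty}
\newcommand\olK{\overline K}

\begin{document}
\title[Critical bridges and arches]
{Strict inequalities\\ for critical bridges and arches\\ of the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{critical weight} of an $n$-step self-avoiding walk is $\mu^{-n}$, where $\mu$ is the connective constant. Two estimates are proved for critical walks on the square lattice. Firstly, the total weight of bridges across a strip of width $T$ \emph{decays polynomially}, on average over $T$. Secondly, the total weight of half-plane walks that begin and end on the boundary is \emph{finite}. The corresponding facts for the hexagonal lattice rest on the parafermionic observable, which is replaced here by an injective reflection principle for planar paths. It follows that the Simon--Lieb inequality between susceptibility and correlation length may be improved by a power.
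\end{abstract}

\keywords{Self-avoiding walk, connective constant, bridge, arch, reflection principle, critical exponent}
\subjclass[2010]{05C30, 82B41, 60K35}

\maketitle

\section{Introduction}\label{sec:intro}

The number $\sigma_n$ of $n$-step self-avoiding walks (SAWs) from a given vertex of a lattice grows at an exponential rate $\mu$, the \emph{connective constant}. Once this growth is cancelled by giving each walk the weight $\mu^{-n}$, the quantities of interest are expected to obey power laws (see \cite{ms}). Two such quantities are the total weight $B_T$ of \emph{bridges}, which cross a strip of width $T$, and the total weight $A$ of \emph{arches}, which leave the boundary of a half-plane and return to it. On the hexagonal lattice these are linked by an exact identity, from which Duminil-Copin and Smirnov \cite{DS} obtained the value of $\mu$. No such identity is known for the square lattice. The aim of this paper is to obtain its principal qualitative consequences by other means.

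There are two main results, both for the square lattice.
\begin{enumerate}
\item[1.] (Theorem \ref{thm:bridge}) There exists $\eps>0$ such that $\sum_{T\le R}B_T=O(R^{1-\eps})$.
\item[2.] (Theorem \ref{thm:arch}) We have $A<\oo$. That is, the critical two-point function of the half-plane is summable along the boundary.
\end{enumerate}
They have the following consequences.
\begin{enumerate}
\item[3.] (Corollary \ref{cor:bn}) The numbers $b_n$ of $n$-step bridges satisfy $\sum_{n\le R}b_n\mu^{-n}=O(R^{1-\eps})$.
\item[4.] (Corollary \ref{cor:chi}) The susceptibility $\chi$ and correlation length $\xi$ satisfy $\chi\ge c\,\xi^{1+\eps/2}$ throughout the subcritical phase.
\item[5.] (Corollary \ref{cor:ads}) The weight of arches remains finite when the boundary is weakly attractive.
\end{enumerate}

The proofs combine the unfolding of Hammersley and Welsh \cite{HW} with the renewal structure of Kesten \cite{hk}. The usual difficulty with unfolding is that many walks may have the same image, so that a polynomial factor is lost at each fold. We show that in the plane the fold may be chosen in such a way that nothing is lost (Proposition \ref{prop:refl}). This allows a horizontal bridge to be turned into a vertical one. A horizontal bridge wanders up and down like a random walk, and we deduce that vertical bridges must double back on a positive proportion of all length-scales. The idea of turning a bridge through a right angle is due to Duminil-Copin and Hammond \cite{DH}, whose `stickbreak' operation is performed at points that are plentiful when the walk is ballistic. No such points are needed here.

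The strict inequalities of Grimmett and Li \cite{GL} concern connective constants, and are proved by surgery at a positive density of places along a walk. Ours concern critical exponents, and the surgery takes place at a positive density of scales.

For the hexagonal lattice, the finiteness of $A$ is contained in \cite{DS}. It was shown in \cite{BBDDG} that $B_T\to0$, a logarithmic rate was obtained in \cite{GM}, and polynomial decay was proved by Krachun and Panagiotis \cite{KP}. The order $T^{-1/4}$ predicted in \cite{LSW} is announced in \cite{OA}. All these works depend on integrability. For $\ZZ^d$, Kesten's work gives $B_T\le1$, and it was proved in \cite{DH} that $\sum_{n\le R}b_n\mu^{-n}=o(R)$. This was recently improved to $O(R/\log\log R)$ by Arik\"ok, Panagiotis, Pischke, and Powell \cite{APPP}. They remark that polynomial decay is expected, and that, among low-dimensional lattices, summability of the boundary two-point function is known only for the hexagonal lattice. Counts and displacements of square-lattice walks are the subject of the recent preprint \cite{CD}, which is not used here.

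Notation is introduced in Section \ref{sec:notation}. The theorems are stated in Section \ref{sec:results}, and their corollaries are derived in Section \ref{sec:cor}. Section \ref{sec:refl} contains the reflection principle, and the theorems are proved in Sections \ref{sec:pf1} and \ref{sec:pf2}.

\section{Notation and definitions}\label{sec:notation}

We take the square lattice with vertex-set $(\ZZ+\frac12)^2$, and write $x$, $y$ for the coordinates. The coordinate $y$ is the \emph{height}, and a \emph{level} is a line $y=\ell$ with $\ell\in\ZZ$. Absolute constants in $(0,\oo)$ are denoted $c$, $C$, and may change from line to line.

A \emph{path} $\pi$ runs along the lattice from the midpoint of an edge, through vertices $\pi_1,\dots,\pi_n$, to the midpoint of an edge. We regard it as a polygonal curve, and identify paths that differ by a translation. Its \emph{weight} is $w(\pi)=\mu^{-n}$, and the weight of a set of paths is the sum of their weights. Weights multiply under concatenation. A \emph{cut-level} of $\pi$ is a level, strictly between the heights of its endpoints, that meets $\pi$ in exactly one point.

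A \emph{bridge} of \emph{span} $T\ge1$ is a self-avoiding path from level $0$ to level $T$ that otherwise lies strictly between these levels. We allow also a trivial bridge of span $0$ and weight $1$. Up to a shift by half an edge, these are the bridges of \cite{ms}. Let $B_T$ be the weight of the bridges of span $T$, and set
\[
K(r)=\sum_{0\le T\le r}B_T .
\]
An \emph{arch} is a self-avoiding path with both endpoints on level $0$ that otherwise lies strictly above this level. Let $A(R)$ be the weight of the arches that reach height $R$, and $A=A(0)$.

A non-trivial bridge is \emph{irreducible} if it has no cut-level. The cut-levels of a bridge divide it into irreducible bridges, called its \emph{pieces}.

\begin{theorem}\cite{hk}, \cite[Sect.\ 4.2]{ms}\label{thm:kesten}
The irreducible bridges have total weight $1$.
\end{theorem}

A \emph{crossing} is a bridge rotated through a right angle so as to run from left to right. By Theorem \ref{thm:kesten}, $w$ is a probability measure $\PP$ on the irreducible crossings. For such a crossing, let $X$ be its span, $Y$ its vertical displacement, and $Z$ its greatest vertical distance from its starting point. The law of $(X,Y,Z)$ is unchanged when $Y$ is replaced by $-Y$. The weight of a set of bridges or crossings with $j$ pieces is the probability that $j$ independent pieces form a member of the set. In particular, if $S_j$ is the sum of $j$ independent copies of $X$, then $B_T=\sum_{j\ge0}\PP(S_j=T)$.

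We record three standard facts. Let $m(r)=\EE(X\wedge r)$. Wald's identity, applied to the variables $X\wedge r$ up to the first $j$ with $S_j>r$, gives
\begin{equation}\label{wald}
K(r)\,m(r)\le 2r,\qquad r\ge1 .
\end{equation}
By the renewal property,
\begin{equation}\label{sub}
\sum_{a\le T\le a+r}B_T\le K(r),\quad\text{whence}\quad K(\lambda r)\le\lceil\lambda\rceil K(r),
\end{equation}
and we use the second inequality freely. Finally, let $\chi(z)=\sum_n\sigma_nz^n$, let $B_T(z)$ be defined as $B_T$ with $\mu^{-1}$ replaced by $z$, and let $B(z)=\sum_TB_T(z)$. Then $\chi(z)\le z^{-1}e^{2(B(z)-1)}$, see \cite[(3.1.13)]{ms}. Take $z=\mu^{-1}(1-r^{-1/2})$, and use $\sigma_n\ge\mu^n$ and $B_T(z)\le(z\mu)^T$, to find that
\begin{equation}\label{log}
K(r)\ge c\log r,\qquad r\ge2 .
\end{equation}

\section{Strict inequalities for bridges and arches}\label{sec:results}

\subsection{Bridges}
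The bound $B_T\le 1$ gives $K(R)\le R+1$. Our first theorem is that the exponent may be strictly reduced.

\begin{theorem}\label{thm:bridge}
There exist $\eps\in(0,1)$ and $C<\oo$ such that, with $\delta=\eps/8$,
\begin{enumerate}
\item[(a)] $K(R)\le CR^{1-\eps}$ for $R\ge1$,
\item[(b)] $B_T\le CK(T)^{-\delta}$ for $T\ge0$.
\end{enumerate}
\end{theorem}

By part (a), $B_T\le T^{-\eps/2}$ for all but $O(R^{1-\eps/2})$ values of $T\le R$. By part (b) and \eqref{log}, $B_T\le C(\log T)^{-\delta}$ for every $T\ge2$.

\subsection{Arches}
It is not evident that $A$ is finite. An arch of height $T$ unfolds to two bridges of span about $T$, but the resulting upper bound $\sum_TB_T^2$ is believed to diverge.

\begin{theorem}\label{thm:arch}
We have $A<\oo$. Furthermore, $A(R)\le CK(R)^{-\delta}$ for $R\ge1$.
\end{theorem}

\subsection{Discussion}
It is predicted that $B_T$ and $A(T)$ both have order $T^{-1/4}$. In the customary notation (see \cite{DG}), the predicted bridge, arch, and size exponents are $\gamma_b=\frac9{16}$, $\gamma_{11}=-\frac3{16}$, and $\nu=\frac34$. Subject to the existence of exponents, Theorem \ref{thm:bridge} corresponds to the strict inequality $\gamma_b<\nu$.

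\begin{remark}
The value of $\eps$ given by the proof is very small. Moreover, we do not prove that $B_T\le T^{-c}$ for \emph{every} large $T$, nor that $A(R)$ decays polynomially. By the above theorems, both would follow from a lower bound $K(R)\ge R^{c}$, which we have been unable to obtain.
\end{remark}

\section{Consequences}\label{sec:cor}

Let $b_n$ be the number of bridges with $n$ vertices. Such a bridge has span at most $n$, and the next corollary follows from Theorem \ref{thm:bridge}(a).

\begin{corollary}\label{cor:bn}
For $R\ge1$, $\sum_{n\le R}b_n\mu^{-n}\le CR^{1-\eps}$.
\end{corollary}

Let $0<z<\mu^{-1}$. Since $B_T(z)$ is supermultiplicative in $T$, we may define $\xi=\xi(z)$ by $e^{-1/\xi}=\lim_TB_T(z)^{1/T}$, and $B_T(z)\le e^{-T/\xi}$. This is the usual correlation length, see \cite[Sect.\ 4.1]{ms}. The Simon--Lieb argument gives $\chi\ge c\,\xi$.

\begin{corollary}\label{cor:chi}
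For $0<z<\mu^{-1}$, $\chi(z)\ge c\,\xi(z)^{1+\eps/2}$.
\end{corollary}

\begin{proof}
We may assume $\xi\ge2$, and we give weight $z$ to each vertex. Consider the self-avoiding curves that start on level $0$, remain above it thereafter, and end at a vertex. Let $H$ be their weight, $H_T$ the weight of those ending at height $T-\frac12$, and $V$ the weight of those that meet no positive level exactly once.

Cutting at the highest level met exactly once, we have $H=B(z)V$. Attach curves counted by $V$ to both ends of a bridge, the lower one upside down. The result is a SAW from which the three parts may be recovered. Hence $V^2B(z)\le z\chi(z)$, and so $H^2\le z\chi(z)B(z)$.

Cutting at the last visit to level $T$, we have $H_{T+T'}\le H_TH_{T'}$. Since $H_T\ge B_T(z)$, it follows that $H_T\ge e^{-T/\xi}$, and so $H\ge\xi/2$. On the other hand,
\[
B(z)\le K(\xi\log\xi)+\sum_{T>\xi\log\xi}e^{-T/\xi}\le C(\xi\log\xi)^{1-\eps}
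\]
by Theorem \ref{thm:bridge}(a). The claim follows.
\end{proof}

Consider SAWs of a half-plane from a given vertex of its boundary row, an $n$-step walk having weight $\mu^{-n}$. Let $a_k$ be the weight of those that make exactly $k$ further visits to the boundary row, the last being at their endpoint.

\begin{corollary}\label{cor:ads}
There exists $t>1$ such that $\sum_{k\ge1}a_kt^k<\oo$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:arch}, $\sum_{k\ge1}a_k=\mu A<\oo$, so that $a_k<1$ for some $k$. Since $a_{k+l}\le a_ka_l$, the sequence decays exponentially.
\end{proof}

\section{A reflection principle}\label{sec:refl}

In this section, heights are measured from the starting point of a path. Let $\hat\pi$ be the curve obtained from $\pi$ by attaching a horizontal ray pointing left at its start, and a horizontal ray pointing right at its end. We call $\pi$ \emph{open} if $\hat\pi$ is a simple curve. Every crossing is open.

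Let $\pi^s$ be the path obtained by reflecting the part of $\pi$ after $\pi_s$ in the horizontal line through $\pi_s$. These operations are commuting involutions which preserve weights and $x$-coordinates. We call $s$ a \emph{record} of $\pi$ if no earlier point of $\pi$ is higher than $\pi_s$, and we call $t$ a \emph{floor} of $\pi$ if every later point is strictly higher than $\pi_t$.

The next lemma is the step at which planarity is essential.

\begin{lemma}\label{lem:exch}
Let $s\le t$ be, respectively, a record and a floor of $\beta$. If $\beta$, $\beta^s$, and $\beta^t$ are open, then so is $\beta^{st}$.
\end{lemma}

\begin{proof}
We may assume $s<t$. Divide $\hat\beta$ at $\beta_s$ and $\beta_t$ into closed arcs $P$, $Q$, $F$. Let $P'$ and $F'$ be the mirror images of $P$ and $F$ in the horizontal lines through $\beta_s$ and $\beta_t$, respectively. Up to a reflection, the extended curves of $\beta^s$, $\beta^t$, $\beta^{st}$ are $P'QF$, $PQF'$, $P'QF'$. The first two are simple, and it suffices to show that $P'\cap F'=\varnothing$.

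The curve $\hat\beta$ separates the plane into an upper component $\Omega^+$ and a lower component $\Omega^-$. Let $p\in P'\setminus\{\beta_s\}$, and let $\Gamma$ be the unbounded part of $P'$ ending at $p$. It is at a positive distance from $Q\cup F$. When $\Gamma$ is translated upwards by a small amount, it therefore misses $Q\cup F$, and it misses $P$ also, since it is then strictly higher than $\beta_s$. Far to the left, the translate lies above $\hat\beta$, and hence all of it lies in $\Omega^+$. Thus $P'$ is contained in the closure of $\Omega^+$. Similarly, $F'$ is contained in the closure of $\Omega^-$.

A common point of $P'$ and $F'$ must therefore lie on $\hat\beta$. However, $P'\cap\hat\beta\subseteq P$ and $F'\cap\hat\beta\subseteq F$, and $P$, $F$ are disjoint.
\end{proof}

A \emph{hairpin} is an open path $\pi$ whose maximal height $u=u(\pi)$ is attained at a vertex, and whose endpoint lies a distance $d=d(\pi)>0$ below this height. Let $\pi_\tau$, $\tau=\tau(\pi)$, be its last vertex of maximal height. The \emph{plain unfolding} $\pi^\tau$ is open, and $\tau$ is both a record and a floor of it. The map $\pi\mapsto\pi^\tau$ is injective on hairpins with a given value of $u$. The point of the next proposition is that $u$ need not be specified exactly.

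\begin{proposition}\label{prop:refl}
Let $a,h\ge0$, and let $\sH$ be the set of hairpins with $a\le u\le a+h$. There exists an injection $\Phi=\Phi_{a,h}$ from $\sH$ to the open paths, of the form $\Phi(\pi)=\pi^s$, where $s=s(\pi)\le\tau(\pi)$ is such that
\begin{enumerate}
\item[(i)] $s$ is a record of $\pi$, and $a\le y(\pi_s)\le a+h$,
\item[(ii)] between indices $s$ and $\tau$, the heights of both $\pi$ and $\pi^s$ lie in $[a-h,a+h]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call $(\beta,s,t)$ a \emph{square} if $\beta$ is open, $s\le t$, the index $s$ is a record of $\beta$ with $y(\beta_s)\ge a$, the index $t$ is a floor of $\beta$, and $\beta^s,\beta^t\in\sH$. We call $\beta^s$ and $\beta^t$ the \emph{sides} of the square. By Lemma \ref{lem:exch}, $(\beta^{st},s,t)$ is then a square also, and it has the same two sides in the opposite order.

Let $\sH_1=\sH$. For $s=1,2,\dots$ in turn, let $\sR_s$ be the set of sides of those squares $(\beta,s,t)$ both of whose sides lie in $\sH_s$, and let $\sH_{s+1}=\sH_s\setminus\sR_s$. Each $\pi\in\sH$ is both sides of the square $(\pi^\tau,\tau,\tau)$, and so belongs to exactly one $\sR_s$, with $s\le\tau$. We set $\Phi(\pi)=\pi^s$. By the symmetry just noted, there is a square $(\Phi(\pi),s,t)$ with both sides in $\sH_s$.

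Suppose that distinct hairpins $\pi\in\sR_s$ and $\pi'\in\sR_{s'}$ have the same image $\beta$. Then $s\ne s'$, say $s<s'$. There is a square $(\beta,s',t')$ with $\beta^{t'}\in\sH_{s'}$. Since $s<s'\le t'$, the triple $(\beta,s,t')$ is also a square, and its sides $\pi$ and $\beta^{t'}$ lie in $\sH_s$. Therefore $\beta^{t'}\in\sR_s$, which contradicts $\beta^{t'}\in\sH_{s'}$. Thus $\Phi$ is injective.

Property (i) is clear. For (ii), let $(\beta,s,t)$ be a square with $\beta=\Phi(\pi)$. After index $t$, the path $\pi$ is strictly below $\pi_t$, so that $\tau\le t$. Up to index $t$, the path $\beta$ agrees with $\beta^t\in\sH$, and so neither $\beta$ nor $\pi$ exceeds height $a+h$. After index $s$, their heights sum to $2y(\pi_s)\ge2a$, and (ii) follows.
\end{proof}

We shall compare $\Phi(\pi)$ with $\pi^\tau$. They agree up to index $s$, where they have not exceeded height $a+h$. Both lie in the band $[a-h,a+h]$ between $s$ and $\tau$. After $\tau$, they are vertical translates of one another, lying at heights at least $a-h$. The endpoint of each has height in $[a+d-h,\,a+d+h]$. Hence:
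\begin{enumerate}
\item[(C1)] a level lower than $a-h$ is a cut-level of $\Phi(\pi)$ if and only if it is a cut-level of $\pi^\tau$,
\item[(C2)] for $0<e<d-2h$, the path $\Phi(\pi)$ has a cut-level at distance $e$ below its endpoint if and only if $\pi^\tau$ does, and such a level is higher than $a+h$.
\end{enumerate}

\section{Proof of Theorem \ref{thm:bridge}}\label{sec:pf1}

The main step is Proposition \ref{prop:turn}, which states that irreducible bridges of span at least $r$ are frequent whenever crossings fluctuate diffusively on the vertical scale $r$. We begin with two lemmas on these fluctuations.

\subsection{Vertical fluctuations of crossings}

The first lemma shows that the vertical extent of a piece is reflected in its displacement.

\begin{lemma}\label{lem:levy}
For $r>0$, $\EE(Z^2;Z<r)\le64\,\EE(Y^2;Z<3r)$.
\end{lemma}

\begin{proof}
Let $\rho>0$, and let $\sE$ be the set of irreducible crossings with $|Y|\ge\rho/2$ and $Z<6\rho$. Consider those with $\rho\le Z<2\rho$ and $|Y|<\rho/2$. By symmetry, at least half of their weight is carried by hairpins with $u=Z$. The injection $\Phi_{\rho,\rho}$ preserves $x$-coordinates, and so maps these hairpins to irreducible crossings. The images have $Y\ge2\rho-\rho/2$ and $Z<6\rho$. Therefore $\PP(\rho\le Z<2\rho)\le3\PP(\sE)$. With $\rho_i=2^{-i}r$,
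\[
\EE(Z^2;Z<r)\le12\sum_{i\ge1}\rho_i^2\,\PP\bigl(\rho_i\le2|Y|,\ Z<3r\bigr)\le64\,\EE(Y^2;Z<3r).\qedhere
\]
\end{proof}

The second lemma bounds the tail of $Z$ when $X$ has a light tail.

\begin{lemma}\label{lem:tall}
For $T\ge1$, $\PP(Z\ge T)\le Cm(T)T^{-1/12}$.
\end{lemma}

\begin{proof}
We may assume that $T$ is an integer. Let $\Lambda=T^{1/12}$ and $q=\PP(X\le\Lambda,\,Z\ge T)$. Since $\PP(X>\Lambda)\le m(T)/\Lambda$, it suffices to bound $q$, which we may assume positive. Let $b$ be the weight of the bridges of span at least $T$ that stay within horizontal distance $3\Lambda$ of their start. We claim that
\begin{equation}\label{qb}
(q/3)^3\le b .
\end{equation}

Choose a finite set $\sI$, with $w(\sI)\ge q/3$, of irreducible crossings that have $X\le\Lambda$ and reach height $T$ above their start. Let $\pi$ be a concatenation of $n\ge2$ pieces, taken alternately from $\sI$ and from its mirror image in a horizontal line. Any two consecutive pieces contain both a rise and a fall of $T$.

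Let $t_1$ be the first index at which $\pi$ is $T$ below its running maximum, and let $\tau_1<t_1$ be the last index at which that maximum was attained. Let $t_2>t_1$ be the first index at which $\pi$ is $T$ above its minimum since $\tau_1$, and let $\tau_2<t_2$ be the last index at which that minimum was attained. Continue alternately for as long as possible, obtaining $\tau_1<\dots<\tau_k$, and cut $\pi$ at the midpoint of the edge following each $\pi_{\tau_i}$.

None of the $k+1$ parts contains both a rise and a fall of $T$. Each therefore meets at most three pieces, and $k+1\ge n/3$. The first and last parts have lengths bounded in terms of $\sI$. Every other part, on reversing the direction of its final half-edge and reflecting if necessary, becomes a bridge counted by $b$. Hence
\[
(q/3)^n\le C(\sI)\sum_{k\ge n/3-1}b^{k-1},
\]
and \eqref{qb} follows on letting $n\to\oo$ (it is trivial if $b\ge1$).

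To estimate $b$, rotate these bridges into crossings, and sum over the number $j$ of pieces. The span is at least $T$ with probability at most $jm(T)/T$. The variable $Y$ is non-degenerate, so that a sum of $l$ independent copies takes any given value with probability at most $Cl^{-1/2}$ (see \cite[Chap.\ III]{Pet}). Taking blocks of $l=\lceil C\Lambda^2\rceil$ pieces, we find that the crossing stays within vertical distance $3\Lambda$ of its start with probability at most $Ce^{-cj/\Lambda^2}$. By the Cauchy--Schwarz inequality,
\[
b\le C\sum_{j\ge1}\bigl(jm(T)/T\bigr)^{1/2}e^{-cj/\Lambda^2}\le C\Lambda^3\bigl(m(T)/T\bigr)^{1/2}.
\]
By \eqref{qb}, $q\le Cm(T)^{1/6}T^{-1/12}$, as required.
\end{proof}

Let $\theta=10^{-3}$. We call $r\in\{2,4,8,\dots\}$ \emph{regular} if
\[
\EE(Z^2;Z<r)\ge\theta r^2\,\PP(Z\ge r).
\]
Given $r$ and a positive integer $N$, a \emph{spacer} is a crossing with between $1$ and $N$ pieces that stays within vertical distance $43r$ of its start. A \emph{riser} is a spacer with exactly $N$ pieces that ends at least $3r$ above its start. A \emph{faller} is the mirror image of a riser in a horizontal line.

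\begin{lemma}\label{lem:riser}
If $r$ is regular, there exists $N=N(r)$ such that the risers have weight at least $c$, and the spacers have weight at least $cN$.
\end{lemma}

\begin{proof}
Let $p=\PP(Z\ge3r)$ and $\zeta=\EE(Y^2\mid Z<3r)\in(0,9r^2]$. Take $N=\lceil36r^2/\zeta\rceil$, so that $36r^2\le N\zeta\le45r^2$. By regularity and Lemma \ref{lem:levy}, $p\le64\zeta/(\theta r^2)$, whence $Np\le C$. The one-vertex crossing shows that $p\le1-\mu^{-1}$. Therefore, $N$ independent pieces all satisfy $Z<3r$ with probability $(1-p)^N\ge c$.

Conditional on this event, the partial sums $W_j$ of their vertical displacements form a symmetric random walk with steps bounded by $3r$. The fourth moment of $W_N$ is at most $\frac{13}4(N\zeta)^2$, and so $W_N\ge3r$ with probability at least $\frac1{12}$, by the Paley--Zygmund inequality. By Kolmogorov's inequality, $\max_j|W_j|>40r$ with probability less than $\frac1{24}$. This proves the first claim. The second follows since, for each $j\le N$, the first $j$ pieces of a riser form a spacer.
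\end{proof}

\subsection{Turning a crossing into a bridge}

For $r=2^j$, write $\olK(r)=\sum_{i=0}^jK(2^i)$.

\begin{proposition}\label{prop:turn}
If $r$ is regular, then $\PP(X\ge3r)\ge c/\olK(r)$.
\end{proposition}

\begin{proof}
Let $N$ be as in Lemma \ref{lem:riser}, and let $D=30000$. A \emph{bend} is a self-avoiding path with the following properties.
\begin{itemize}
\item It starts at the midpoint of a horizontal edge. Thereafter it lies strictly to the right of this point, and within vertical distance $Dr$ of it.
\item It ends on a level at least $100r$ above its start, and otherwise lies strictly below this level.
\item It has no cut-level at distance $100r$ or more above its start.
\end{itemize}
For a bend $\alpha$, let $\alpha^*$ be obtained by rotating $\alpha$ through a half-turn and reversing its direction. Let $v$ be the weight of the bends. We shall prove that
\begin{gather}
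N\le Cv^2\,\olK(r),\label{lower}\\
v^2\le CN\,\PP(X\ge3r),\label{upper}
\end{gather}
and the proposition follows.

\smallskip\noindent
\emph{Proof of \eqref{lower}.}
Let $\sC$ be the set of crossings formed of a spacer, followed by $50$ risers and then $50$ fallers. The constituents may be recovered by counting pieces, so that $w(\sC)\ge cN$. Each $\pi\in\sC$ is a hairpin with $u,d\ge100r$, and it stays within vertical distance $5000r$ of its start.

Call a cut-level of a crossing \emph{inner} if it is at least $100r$ above the start and at least $100r$ below the end. For $\pi\in\sC$, the crossing $\pi^\tau$ has an inner cut-level at height $u+\frac12$. Let $\rho(\pi)\in[\frac12,10^4r]$ be the greatest distance between an inner cut-level of $\pi^\tau$ and the height $u$. For $i\ge0$, let $\sC_i$ be the set of $\pi\in\sC$ with $2^{i-1}\le\rho(\pi)<2^i$.

Fix $i$, and set $h=2^{i-3}$. For $\pi\in\sC_i$, choose $a\in h\ZZ$ with $a\le u<a+h$, and let $\beta=\Phi_{a,h}(\pi)$. This is a crossing that stays within vertical distance $\frac12Dr$ of its start. Note that $4h\le\rho<8h$.

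We claim that $\beta$ has an inner cut-level, and that all its inner cut-levels lie within distance $11h$ of the height $a$. The crossing $\pi^\tau$ has an inner cut-level at one of the heights $u\pm\rho$. Since $u-\rho<a-h$ and $d-\rho<d-2h$, either (C1) or (C2) provides a corresponding cut-level of $\beta$, and this is inner because $u,d\ge100r$. Conversely, an inner cut-level of $\beta$ to which (C1) or (C2) applies corresponds to an inner cut-level of $\pi^\tau$, and so lies within distance $\rho+h$ of $a$. Any other lies in $[a-h,a+3h]$. The claim is proved.

Given $\beta$, there are thus at most $23$ possibilities for $a$, and hence for $\pi\in\sC_i$. Cut $\beta$ at its lowest and highest inner cut-levels. The three parts are a bend, a bridge of span at most $22h$, and a path $\alpha^*$ with $\alpha$ a bend. Therefore,
\[
w(\sC_i)\le23\,v^2K(2^{i+2}).
\]
Summing over those $i$ with $2^{i-1}\le10^4r$, we obtain \eqref{lower}.

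\smallskip\noindent
\emph{Proof of \eqref{upper}.}
A \emph{connector} is a crossing formed of a spacer, $D$ risers, a faller, and $D$ further risers. The connectors have weight at least $cN$, and each has at most $CN$ pieces. If a connector starts at height $y_1$ and ends at height $y_2$, then $5Dr\le y_2-y_1\le Cr$, and all its heights lie in $[y_1-86r,\,y_2+86r]$.

Let $\kappa$ be a connector, let $\alpha_1$, $\alpha_2$ be bends, and let $\beta_1$, $\beta_2$ be bridges of span at most $r$. Consider the concatenation
\[
\omega=\beta_1\,\alpha_1^*\,\kappa\,\alpha_2\,\beta_2 .
\]
The paths $\alpha_1^*$, $\kappa$, $\alpha_2$ occupy consecutive vertical strips. The first begins at its strictly lowest point, of height at most $y_1-100r$, and does not exceed $y_1+Dr$. The last ends at its strictly highest point, of height at least $y_2+100r$, and does not go below $y_2-Dr$. Thus $\alpha_1^*\kappa\alpha_2$ is a bridge, and so $\omega$ is a bridge, of span at most $Cr$. The faller descends through $3r$ consecutive levels, none of which can be a cut-level of $\omega$. Hence $\omega$ has a piece of span at least $3r$. The set of all such $\omega$ therefore has weight at most $K(Cr)^2\,\PP(X\ge3r)$.

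We show next that a given $\omega$, started on level $0$, arises in at most $CN^2$ ways. Choose multiples $h_1$, $h_2$ of $r$ with
\[
y_1-100r<h_1<y_1-86r,\qquad y_2+86r<h_2<y_2+100r .
\]
There are at most $C$ possibilities for $(h_1,h_2)$. The part $\omega'$ of $\omega$ from its last visit to height $h_1$ to its first visit to height $h_2$ begins in $\alpha_1^*$ and ends in $\alpha_2$. Call a point of $\omega'$ a \emph{joint} if it is the only point of $\omega'$ on some line $x=k$, $k\in\ZZ$. The joints lying on $\kappa$ are precisely the endpoints of its pieces. The first visit of $\omega'$ to height $h_1+2Dr$ lies on $\kappa$. Counting joints backwards and forwards from this point, we find at most $(CN)^2$ possibilities for the two ends of $\kappa$. Once these are known, $\alpha_2$ ends at the lowest cut-level of $\alpha_2\beta_2$ of height at least $y_2+100r$, or at the end of $\omega$ if there is none. The start of $\alpha_1^*$ is found similarly.

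In conclusion,
\[
cN\,v^2K(r)^2\le CN^2K(Cr)^2\,\PP(X\ge3r),
\]
and \eqref{upper} follows by \eqref{sub}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:bridge}(a)]
Let $0<\eps\le\frac1{48}$, to be chosen below. By \eqref{wald}, it suffices to show that $m(2^J)>2^{\eps J}$ for all large $J$. Suppose on the contrary that $m(R)\le R^\eps$, where $R=2^J$ and $J$ is large.

We show first that many scales are regular. Let $g(r)=\EE\bigl((Z/r)^2\wedge1\bigr)$. Then $g(1)>0$ and, by Lemma \ref{lem:tall},
\[
g(R)\le R^{-1}+\PP(Z\ge R^{1/2})\le CR^{-1/48}.
\]
We always have $g(r/2)\le4g(r)$. If $r$ is not regular, then
\[
g(r/2)\le4r^{-2}\,\EE(Z^2;Z<r)+\PP(Z\ge r)\le(1+4\theta)g(r).
\]
The number $n$ of $j\le J$ with $2^j$ regular therefore satisfies $4^n(1.004)^J\ge c\,2^{J/48}$. For large $J$, this implies that $2^j$ is regular for at least $J/200$ values of $j<J$.

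Let $\lambda_j=\log_2\bigl(m(2^j)/m(2^{j-1})\bigr)\ge0$. Since $m(1)=1$,
\begin{equation}\label{sumlam}
\lambda_1+\dots+\lambda_J\le\eps J .
\end{equation}
Call $j$ \emph{steep} if $\lambda_{i+1}+\dots+\lambda_j>\frac12(j-i)$ for some $0\le i<j$. Working downwards from $J$, we may cover the steep indices by disjoint intervals $(i,j]$ of this type. By \eqref{sumlam}, at most $2\eps J$ indices are steep.

Suppose that $j$ is not steep and that $r=2^j$ is regular. For $i\le j$ we have $m(2^i)\ge2^{-(j-i)/2}m(r)$, and so, by \eqref{wald},
\[
\olK(r)\le\sum_{i=0}^j\frac{2^{i+1}}{m(2^i)}\le\frac{7r}{m(r)} .
\]
By Proposition \ref{prop:turn},
\[
m(2r)-m(r)\ge r\,\PP(X\ge3r)\ge c\,m(r).
\]
Thus $\lambda_{j+1}\ge c_0$, for an absolute constant $c_0>0$. It follows from \eqref{sumlam} that $\eps\ge c_0(\frac1{200}-2\eps)$, which is false if $\eps$ is sufficiently small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bridge}(b)]
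Let $T,j\ge1$. The variable $X$ takes each of the values $1$ and $2$ with positive probability. Condition on which of the $j$ summands of $S_j$ lie in $\{1,2\}$, say $l$ of them, and on the values of the others. The conditional law $f$ of $S_j$ is then a translate of a binomial law with $l$ trials and a fixed parameter in $(0,1)$. It is unimodal, with $\max f\le C(l+1)^{-1/2}$. Each set $\{f>t\}$ is an interval of at most $1/t$ integers. By \eqref{sub} and part (a), with $B_k=0$ for $k<0$,
\[
\sum_kf(k)B_{T-k}\le\int_0^{\max f}K(1/t)\,dt\le C(l+1)^{-\eps/2}.
\]
Averaging over $l$, which is binomial with $j$ trials, we obtain
\[
\sum_{i\ge j}\PP(S_i=T)=\EE(B_{T-S_j})\le Cj^{-\eps/2}.
\]
By \eqref{wald}, $\sum_{i<j}\PP(S_i=T)\le j^2m(T)/T\le2j^2/K(T)$. The claim follows on taking $j=\lceil K(T)^{1/4}\rceil$.
\end{proof}

\section{Proof of Theorem \ref{thm:arch}}\label{sec:pf2}

The idea is to remove a bridge from each leg of an arch, and to apply Proposition \ref{prop:refl} to the remainder. The spans of the two bridges have a prescribed difference, and this is where Theorem \ref{thm:bridge} enters. By part (b) of that theorem,
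\begin{equation}\label{G}
G(R):=\sum_{T\le R}B_T^2\le C\sum_{T\le R}B_TK(T)^{-\delta}\le CK(R)^{1-\delta}.
\end{equation}

Fix $T\in\{32,64,\dots\}$, and let $A_T$ be the weight of the arches with maximal height in $[T,2T)$. For a non-trivial bridge $\beta$, let $X'(\beta)$ and $X''(\beta)$ be the spans of its first and last pieces, and write
\[
f(\beta)=\frac{X'(\beta)\wedge T}{T}\cdot\frac{X''(\beta)\wedge T}{T}.
\]
Let $\Sigma$ be the sum of $w(\beta)f(\beta)$ over the bridges with span in $[T/2,5T]$.

\begin{lemma}\label{lem:core}
We have that $A_T\le CG(2T)\Sigma$.
\end{lemma}

\begin{proof}
By symmetry, we need consider only arches that end to the right of their start. Let such an arch have maximal height $M\in[T,2T)$. Its last highest vertex divides it into a first and a second \emph{leg}. Call a level $\ell\in[0,M)$ \emph{simple} for a leg if the leg meets it exactly once. Level $0$ is simple for both legs.

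Let $e_1$, $e_2$ be independent and uniform on $[T/2,T]$. Let $\ell_i$ be the highest simple level of the $i$th leg with $M-\ell_i\ge e_i$. The \emph{core} $\pi$ is the part of the arch between the point of the first leg on level $\ell_1$ and the point of the second leg on level $\ell_2$.

The core is open, for the following reason. Extend each leg by vertical rays, upwards from the top vertex and downwards from level $0$. Each extended leg separates the plane into a left and a right component. Apart from the top vertex, the second leg lies to the right of the extended first leg, and the first leg to the left of the extended second. Since $\ell_1$ is simple, the leftward ray from the start of $\pi$ lies to the left of the extended first leg, and so misses the second leg. Likewise, the rightward ray from the end of $\pi$ misses the first leg. It then lies to the right of the extended first leg, and so misses the other ray.

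Thus $\pi$ belongs to the set $\sC$ of hairpins with $u,d\in[T/2,2T]$ for which $\pi^\tau$ is a bridge. An arch with core $\pi$ is determined by two bridges whose spans $\ell_1,\ell_2\le2T$ have the prescribed difference $d-u$. By the Cauchy--Schwarz inequality, such pairs have weight at most $G(2T)$. Furthermore, the maximality of the $\ell_i$ requires that
\[
u-X'(\pi^\tau)<e_1\le u,\qquad d-X''(\pi^\tau)<e_2\le d,
\]
an event with probability at most $4f(\pi^\tau)$. Therefore,
\[
A_T\le8G(2T)\sum_{\pi\in\sC}w(\pi)f(\pi^\tau).
\]

Let $h=T/16$. For $\pi\in\sC$, choose $a\in h\ZZ$ with $a\le u<a+h$, and let $\beta=\Phi_{a,h}(\pi)$. There are at most $25$ values of $a$. We have $a-h\ge T/4$ and $d-2h\ge T/4$. By the description following Proposition \ref{prop:refl}, $\beta$ is a bridge with span in $[T/2,5T]$. By (C1) and (C2),
\[
X'(\beta)\ge X'(\pi^\tau)\wedge\tfrac14T,\qquad X''(\beta)\ge X''(\pi^\tau)\wedge\tfrac14T,
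\]
whence $f(\pi^\tau)\le16f(\beta)$. The lemma follows by the injectivity of $\Phi_{a,h}$.
\end{proof}

\begin{lemma}\label{lem:Sigma}
With $\Delta=K(6T)-K(T/8)$, we have that $\Sigma\le C\Delta/K(T)^2$.
\end{lemma}

\begin{proof}
Let $p=\PP(T/6\le X\le5T)$. Place an irreducible bridge with span in $[T/6,5T]$ between two bridges of span at most $T/8$. The result has span in $(T/8,6T]$, and it determines its three parts. Hence $pK(T/8)^2\le\Delta$, and so $p\le C\Delta/K(T)^2$.

The irreducible bridges contribute at most $p$ to $\Sigma$. Any other bridge in the sum consists of a first piece, a middle bridge, and a last piece, at least one of which has span in $[T/6,5T]$. By \eqref{wald}, $\EE(X\wedge T)/T\le2/K(T)$. Therefore,
\[
\Sigma\le p+\Bigl(\frac2{K(T)}\Bigr)^2\Delta+2p\,K(5T)\,\frac2{K(T)}\le\frac{C\Delta}{K(T)^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arch}]
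By \eqref{G} and Lemmas \ref{lem:core}--\ref{lem:Sigma},
\[
A_T\le C\,\frac{K(6T)-K(T/8)}{K(T)^{1+\delta}}\le C\int_{K(T/8)}^{K(6T)}\frac{dt}{t^{1+\delta}} .
\]
As $T$ ranges over the powers of $2$, the intervals of integration have bounded overlap. Summing over $T\ge R/2$, we obtain
\[
A(R)\le CK(R/16)^{-\delta}\le CK(R)^{-\delta},\qquad R\ge64 .
\]
Finally, plain unfolding maps the arches of a given maximal height $M$ injectively to bridges of span $2M$, and so these arches have weight at most $1$. Hence $A\le64+A(64)<\oo$, and the bound on $A(R)$ extends to $R\ge1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APPP} E. Arik\"ok, C. Panagiotis, N. Pischke, and T. Powell, \emph{Quantitative sub-ballisticity of self-avoiding walk on $\ZZ^d$}, (2026), arXiv:2610.40520.

\bibitem{BBDDG} N. R. Beaton, M. Bousquet-M\'elou, J. de Gier, H. Duminil-Copin, and A. J. Guttmann, \emph{The critical fugacity for surface adsorption of self-avoiding walks on the honeycomb lattice is $1+\sqrt2$}, Comm. Math. Phys. \textbf{326} (2014), 727--754.

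\bibitem{CD} \emph{Counting and displacement of square-lattice self-avoiding walks}, (2026), arXiv:2612.12470.

\bibitem{DH} H. Duminil-Copin and A. Hammond, \emph{Self-avoiding walk is sub-ballistic}, Comm. Math. Phys. \textbf{324} (2013), 401--423.

\bibitem{DS} H. Duminil-Copin and S. Smirnov, \emph{The connective constant of the honeycomb lattice equals $\sqrt{2+\sqrt2}$}, Ann. Math. \textbf{175} (2012), 1653--1665.

\bibitem{DG} B. Duplantier and A. J. Guttmann, \emph{New scaling laws for self-avoiding walks: bridges and worms}, (2019), arXiv:1908.03872.

\bibitem{GM} A. Glazman and I. Manolescu, \emph{Self-avoiding walk on $\ZZ^2$ with Yang--Baxter weights: universality of critical fugacity and 2-point function}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{56} (2020), 2281--2300.

\bibitem{GL} G. R. Grimmett and Z. Li, \emph{Strict inequalities for connective constants of transitive graphs}, SIAM J. Discrete Math. \textbf{28} (2014), 1306--1333.

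\bibitem{HW} J. M. Hammersley and D. J. A. Welsh, \emph{Further results on the rate of convergence to the connective constant of the hypercubical lattice}, Quart. J. Math. Oxford \textbf{13} (1962), 108--110.

\bibitem{hk} H. Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. \textbf{4} (1963), 960--969.

\bibitem{KP} D. Krachun and C. Panagiotis, \emph{Quantitative sub-ballisticity of self-avoiding walk on the hexagonal lattice}, (2023), arXiv:2310.17299.

\bibitem{LSW} G. F. Lawler, O. Schramm, and W. Werner, \emph{On the scaling limit of planar self-avoiding walk}, Proc. Sympos. Pure Math., vol. 72, Part 2, Amer. Math. Soc., 2004, pp. 339--364.

\bibitem{ms} N. Madras and G. Slade, \emph{The Self-Avoiding Walk}, Birkh\"auser, Boston, 1993.

\bibitem{OA} OpenAI, \emph{Critical strip-crossing mass on the honeycomb lattice}, preprint (2026), \url{github.com/openai/math}.

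\bibitem{Pet} V. V. Petrov, \emph{Sums of Independent Random Variables}, Springer, Berlin, 1975.

\end{thebibliography}

\end{document}
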